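\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\Ss}{\mathbb S}
\newcommand{\E}{\mathbb E}
\newcommand{\I}{\mathcal I}
\newcommand{\One}{\mathbf 1}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Oq}{O_{\preceq}}
\newcommand{\Oi}{O(\lambda^\infty)}
\newcommand{\vint}[1]{\langle #1\rangle}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[Forward-peaked RTE from waves]{Derivation of the forward-peaked radiative transfer equation from waves in a static random medium}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We derive the radiative transfer equation in the forward-peaked regime from the Schr\"odinger equation with a weak, time-independent Gaussian potential having long-range correlations. The result holds in every dimension $d\geq2$ and for every order $s\in(0,1)$ of the limiting fractional scattering operator, so it covers the Henyey--Greenstein and Kolmogorov spectra. The convergence is valid for arbitrary initial data, with overwhelming probability and at an algebraic rate. The total cross section is infinite, and the proof uses no expansion in the number of collisions. Its main tool is an averaging lemma in operator norm, obtained by passing to a one-way dispersion relation and exposing the medium slab by slab. The estimates survive beyond the kinetic time, and spatial diffusion follows as well.
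\end{abstract}
\maketitle

\section{Introduction}
\subsection{Waves in random media and the forward-peaked regime}
The energy of a wave travelling through a weakly disordered medium is expected to obey a radiative transfer equation (RTE) whose scattering kernel is the power spectrum of the disorder; see \cite{RPK} for the formal theory. The basic model is
\begin{equation}\label{schr}
\left\{\begin{array}{cl}
i\partial_t\psi=-\tfrac12\Delta\psi+\lambda V(x)\psi\,,&\text{in }\ (0,\infty)\times\R^d,\\
\psi=\psi_o\,,&\text{on }\ \{t=0\}\times\R^d,
\end{array}\right.
\end{equation}
where $d\geq2$ and $\lambda>0$ is small. The initial state is deterministic, has unit $L^2$ norm, and may depend on $\lambda$. The medium is static: $V$ is a real centered Gaussian field on $\R^d$, normalized by $V(0)=0$, with
\[
\E|V(x)-V(y)|^2=2\int_{\R^d}\big(1-\cos k\cdot(x-y)\big)\,\sigma(k)^2\,dk\,.
\]
We assume that $\sigma$ is real, radial and smooth away from the origin, and that for some $s\in(0,1)$ and all $\beta,n$,
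\begin{equation}\label{sigma}
|\partial^\beta\sigma(k)|\leq C_{\beta,n}\,|k|^{-\frac{d-1}2-s-|\beta|}\,\vint{k}^{-n},\qquad \vint k=\sqrt{1+|k|^2}\,.
\end{equation}
Almost surely $V$ is smooth and grows sublinearly, so the Hamiltonian is essentially self-adjoint. In the variables $T=\lambda^2t$, $X=\lambda^2x$, the golden rule predicts that the phase space density $u(T,X,p)$ solves
\begin{equation}\label{rte}
\partial_Tu+p\cdot\nabla_Xu=\I(u)\,,
\end{equation}
where, for $p=v\theta$ with $v>0$ and $\theta\in\Ss^{d-1}$,
\begin{equation}\label{scat}
\I(u)(v\theta)=2\pi v^{d-2}\;\text{p.v.}\!\int_{\Ss^{d-1}}\big(u(v\theta')-u(v\theta)\big)\,\sigma\big(v(\theta-\theta')\big)^2\,d\theta'.
\end{equation}

Suppose that $\sigma(k)^2=|k|^{-(d-1)-2s}$ for $|k|\leq2$. At unit speed the kernel in \eqref{scat} is then a multiple of
\[
(1-\theta\cdot\theta')^{-\frac{d-1}2-s}.
\]
This is the forward-peaked regime. Alonso and Sun \cite{AS} identified its scattering operator with a fractional Laplace--Beltrami operator, proved well-posedness and smoothing, and obtained the equation as a limit of transport equations with Henyey--Greenstein kernels. Further analysis can be found in \cite{GPR,BP}. For $s<\frac12$ the corresponding medium is stationary up to an additive constant, and its correlations decay like $|x|^{2s-1}$. For $s=\frac12$ it is logarithmically correlated, and for $s>\frac12$ it is a fractional Brownian field at large scales. In dimension three, $s=\frac56$ gives Kolmogorov's law $|k|^{-11/3}$. The Henyey--Greenstein kernel with anisotropy $g\in[\frac12,1]$ corresponds to $\sigma(k)^2=((1-g)^2+g|k|^2)^{-3/2}$ on $|k|\le2$, which is compatible with \eqref{sigma} for $s=\frac12$, uniformly in $g$.

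The purpose of this work is to derive \eqref{rte} from \eqref{schr}. For rapidly decaying correlations this was done by Spohn \cite{Sp} for short kinetic times and by Erd\H os and Yau \cite{EY} for all kinetic times. Self-averaging on the lattice is proved in \cite{Ch}, and times beyond the kinetic scale are reached in \cite{ESY,He,BDH}. In all these works the total cross section is finite. For long-range correlations, Gomez \cite{Go} obtained a singular RTE when the potential is a Markov process in time; see also \cite{BKR2}. The geometric optics regime \cite{BKR1} leads to the ordinary Laplace--Beltrami operator. Related questions for classical particles are discussed in \cite{DP,NSV}. To our knowledge, the forward-peaked equation has not been derived from a wave equation in a static medium for any value of $s$.

The obstacle is easy to quantify. Fluctuations of $V$ at length $r$ scatter at rate $\lambda^2r^{2s}$, so the number of collisions in one kinetic time grows like a power of $1/\lambda$. Moreover, crossing one such fluctuation changes the phase by $\lambda r^{s+1/2}$. For $\lambda^{-2/(1+2s)}<r<\lambda^{-2}$, even a single collision is therefore outside the reach of perturbation theory.

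\subsection{Notion of solution, results and plan of the proof}
For a symbol $a(X,p)=\iint\hat a(\xi,y)e^{i(\xi\cdot X+y\cdot p)}d\xi\,dy$, let $\Op(a)$ be the Weyl quantization of $a(\lambda^2x,p)$, that is,
\begin{equation}\label{weyl}
\Op(a)=\iint\hat a(\xi,y)\,\mathcal T_{\xi,y}\,d\xi\,dy\,,\qquad \mathcal T_{\xi,y}=e^{i(\lambda^2\xi\cdot x+y\cdot p)},\quad p=-i\nabla_x\,.
\end{equation}
The rescaled Wigner transform of the solution of \eqref{schr} is defined by
\[
\vint{u^\lambda(T),a}=\big\langle\psi(T/\lambda^2),\Op(a)\,\psi(T/\lambda^2)\big\rangle\,.
\]
Let $\mathcal D$ be the space of real functions in $\mathcal C_c^\infty(\R^d\times(\R^d\setminus\{0\}))$. For $a\in\mathcal D$, let $a_T\in\mathcal D$ be the solution, given by Lemma \ref{dual}, of the dual problem
\begin{equation}\label{dualeq}
\partial_Ta_T=p\cdot\nabla_Xa_T+\I(a_T)\,,\qquad a_0=a\,.
\end{equation}
The solution of \eqref{rte} with a finite measure $u_o$ as initial state is defined by $\vint{u(T),a}=\vint{u_o,a_T}$. Since $\I$ is symmetric, the solutions constructed in \cite{AS} are solutions in this sense.

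\begin{Theorem}\label{main}
Let $d\geq2$ and $s\in(0,1)$, and assume \eqref{sigma}. There is $\kappa=\kappa(d,s)>0$ with the following properties.

\noindent(1) (Kinetic approximation with a rate) For every $a\in\mathcal D$ and $n\geq1$,
\[
\mathbb P\Big(\sup_{0\leq T\leq\lambda^{-\kappa}}\big|\vint{u^\lambda(T),a}-\vint{u^\lambda(0),a_T}\big|>\lambda^\kappa\Big)\leq C\lambda^n.
\]
The constant $C$ is independent of $\psi_o$, and it depends on $\sigma$ only through the constants in \eqref{sigma}.

\noindent(2) (Convergence to the forward-peaked RTE) Suppose that $u^\lambda(0)\to u_o$ in $\mathcal D'$ as $\lambda\to0$, and let $u$ solve \eqref{rte} with initial state $u_o$. Then $\vint{u^\lambda(T),a}\to\vint{u(T),a}$ in probability, locally uniformly in $T$, for every $a\in\mathcal D$.

\noindent(3) (Diffusion) Suppose that $\sigma$ does not vanish near the origin and that $\psi_o$ is a fixed Schwartz function, with unitary Fourier transform $\hat\psi_o$. Let $T=\lambda^{-\kappa}$. For $\phi\in\mathcal C_c^\infty(\R^d)$ and $g\in\mathcal C^\infty_c(0,\infty)$,
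\[
\big\langle u^\lambda(T),\phi(X/\sqrt T)\,g(|p|)\big\rangle\longrightarrow\int\big(e^{D(|p|)\Delta}\phi\big)(0)\,g(|p|)\,|\hat\psi_o(p)|^2\,dp
\]
in probability. Here $D(v)=v^2/(d\,\nu_1(v))$, and $-\nu_j(v)$ denotes the eigenvalue of $\I$ on spherical harmonics of degree $j$ at speed $v$.
\end{Theorem}

The range of $s$ is the largest possible, since \eqref{scat} diverges for the pure power law with $s=1$. The exponent $\kappa$ is small, and we make no attempt to optimize it.

Theorem \ref{main} is proved in Section 6. Section 2 splits the medium into independent scales. Section 3 contains the main new estimate: the force exerted by the scale $r$ transfers a momentum of at most about $\lambda r^{s-1}\sqrt t$ in time $t$, in operator norm. It is proved for a modified dispersion relation under which all waves move in one direction, whatever the potential. Such a wave depends only on the medium behind it, and this produces an operator-valued martingale. The idea of looking ahead along the free trajectory comes from the classical theorem of Kesten and Papanicolaou \cite{KP}. Section 4 transfers the estimate to the true Hamiltonian. Section 5 shows that a wave rarely returns to the place where it was scattered. The combined use of the noncommutative Khintchine inequality, Fourier restriction and Gaussian concentration of resolvent entries in Sections 4 and 5 is taken from the work of Black, Drogin and Hern\'andez \cite{BDH} on the Anderson model. In place of their self-consistent equation we use a virial identity, which tolerates the large scales. In Section 6, one Gaussian integration by parts then yields the operator $\I$.

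\section{Basic Properties of the Medium and of the Scattering Operator}

\subsection{Scales and conventions}
We write $H_0=|p|^2/2$, and $\|\cdot\|$ for the $L^2$ norm or the operator norm. Inner products are antilinear in the first entry. Fix a smooth radial $\chi:\R^d\to[0,1]$ equal to $1$ for $|x|\leq1$ and to $0$ for $|x|\geq2$. The exponent $\kappa$ will be chosen last, $\lambda$ is always small, and
\[
q=\lambda^{-\kappa},\qquad L=q^2\lambda^{-2},\qquad \rho=\lambda^{-(1-s)/4}.
\]
The letter $K$ denotes exponents that depend only on $d$ and $s$, \emph{and never on} $\kappa$. The constants $C,c$ are independent of $\lambda$ and $\psi_o$.

An event holds with overwhelming probability (w.o.p.) if its complement has probability $O(\lambda^n)$ for every $n$. We write $Y\preceq y$, or $Y=\Oq(y)$, if $\|Y\|\leq q^Ky$ w.o.p. We write $Y=\Oi$ if $\|Y\|\leq\lambda^n$ w.o.p.\ for every $n$.

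Call $Y$ polynomially bounded if $\E\|Y\|^n\leq C_n\lambda^{-Cn}$ for all $n$. For such $Y$, and deterministic $y\geq\lambda^C$, the relation $Y\preceq y$ is equivalent to $\E\|Y\|^n\leq C_n(q^Ky)^n$ for all $n$. It is therefore preserved by conditional expectations. Every quantity that we average below is polynomially bounded, by unitarity and the trivial resolvent bound. Also, a bound that is uniform in finitely many parameters of polynomial size holds for the supremum over these parameters, provided the Lipschitz constant is polynomially bounded. This follows from a union bound on a grid, and it will be used without further comment.

\subsection{Decomposition of the medium}
Take a smooth radial partition $\sum_r\chi_r^2=1$ of $\R^d\setminus\{0\}$, indexed by $r=1,2,4,\dots$. Here $\chi_1$ vanishes for $|k|\leq\frac12$, and the other $\chi_r$ are dilates of one function, supported in $\{\frac1{2r}\leq|k|\leq\frac2r\}$. By \eqref{sigma}, the real functions
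\[
\zeta_r(x)=(2\pi)^{-d/2}\int e^{ik\cdot x}\sigma\chi_r\,dk\quad\text{satisfy}\quad|\partial^\beta\zeta_r(x)|\leq C_{\beta,n}\,r^{s-\frac{d+1}2-|\beta|}\vint{x/r}^{-n}.
\]
With independent white noises $\Xi_r$, the potential in \eqref{schr} can be realized as
\[
V^\star=\sum_r\big(V_r^\star-V_r^\star(0)\big),\qquad V^\star_r(x)=\int\zeta_r(x-w)\,\Xi_r(dw)\,.
\]
We now truncate it. For $\alpha=(r,w)$ with $r\leq L$, put
\[
\tilde\zeta_r(x)=\chi\Big(\frac{2x}{qr}\Big)\zeta_r(x)\,,\qquad\zeta_\alpha(x)=\chi\Big(\frac w{2qL}\Big)\tilde\zeta_r(x-w)\,,\qquad V_r=\int\zeta_{(r,w)}\,\Xi_r(dw)\,.
\]
\emph{From now on} $V$ and $H$ denote
\[
V=\sum_{r\leq L}V_r+V_\infty\,,\qquad V_\infty=\chi(x/L)\sum_{r>L}\big(V^\star_r-V_r^\star(0)\big)\,,\qquad H=H_0+\lambda V.
\]
Then $V^\star-V$ is a random constant plus a function that is $\Oi$ uniformly on $\{|x|\leq L\}$, and bounded everywhere by $\lambda^{-C}\vint x$ w.o.p. Gaussian moment bounds and the Sobolev inequality on cubes of side $r$ give, for each $\beta$,
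\begin{equation}\label{Vr}
\|\partial^\beta V_r\|_\infty\leq q\,r^{s-\frac12-|\beta|}\quad\text{w.o.p.}
\end{equation}
The same holds for $V_\infty$ with $r=L$. In particular, $V$ and its partial sums obey
\begin{equation}\label{Vsup}
\|\nabla V\|_\infty\preceq1\,,\qquad\|\lambda V\|_\infty\preceq\lambda+\lambda^{2-2s}\preceq\rho^{-4}.
\end{equation}
For $R\leq L$ define
\[
W_R=\sum_{r<R}V_r\,,\qquad U_R=V-W_R\,,\qquad S_R=\sigma^2\sum_{r<R}\chi_r^2\,.
\]
Write $\int_Rd\alpha$ for $\sum_{r<R}\int dw$, and $\E_R$ for the expectation over the noises $\Xi_r$ with $r<R$. If $R\geq q$, then \eqref{Vr} shows that the Fourier transform of $\partial^\beta U_R$ is $\Oi$ in $L^1$ outside any fixed neighborhood of the origin. Hence
\begin{equation}\label{plocal}
\One_{Q'}(p)\,\partial^\beta U_R\,\One_Q(p)=\Oi\quad\text{for fixed sets with }\operatorname{dist}(Q,Q')>0\,.
\end{equation}

\subsection{The dual equation}
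Fix a compact annulus $\mathcal A\subset\R^d\setminus\{0\}$ centered at the origin. A real symbol $a$, possibly depending on $\lambda$, is \emph{admissible} if it is supported in $\{|X|\leq q\}\times\mathcal A$ and each of its derivatives is bounded uniformly in $\lambda$.

Let $\I_R$ be the operator \eqref{scat} with $S_R$ in place of $\sigma^2$. The mean of $f(\theta')-f(\theta)$ over $\{|\theta'-\theta|=h\}$ is $O(h^2\|f\|_{\mathcal C^2})$. Therefore, on $\mathcal A$, the operator $\I_R$ and its derivatives in $v$ map $\mathcal C^2(\Ss^{d-1})$ to $\mathcal C(\Ss^{d-1})$ uniformly in $R$, and
\begin{equation}\label{IR}
\|\I(f)-\I_R(f)\|_\infty\leq CR^{2s-2}\|f\|_{\mathcal C^2}\,.
\end{equation}

\begin{Lemma}\label{dual}
For admissible $a$, problem \eqref{dualeq} has a unique smooth solution with compact support on bounded time intervals. For $T\leq q$ it is supported in $\{|X|\leq Cq\}\times\mathcal A$, and
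\begin{equation}\label{symb}
\iint\vint\xi^n\vint y^n\big(|\hat a_T|+|\partial_T\hat a_T|\big)\,d\xi\,dy\leq C q^{K_n},
\end{equation}
with $K_n$ depending only on $n$ and $d$.
\end{Lemma}
\begin{proof}
First replace $\I$ by $\I_R$, whose kernel is smooth and bounded. The solution is smooth, has the stated support and obeys the maximum principle.

Let $\Gamma$ be any product of derivatives in $X$ and generators of simultaneous rotations of $(X,\theta)$. It commutes with the equation, so $\Gamma a_T$ is bounded by a power of $q$. A derivative in $\theta$ alone is a combination of these vector fields with coefficients $O(q)$. Next, $\Gamma\partial_v^ja_T$ solves the equation with a source formed by $\theta\cdot\nabla_X\Gamma\partial_v^{j-1}a_T$ and $(\partial_v^i\I_R)\Gamma\partial_v^{j-i}a_T$, $1\leq i\leq j$. Induction on $j$ bounds every derivative by a power of $q$, uniformly in $R$.

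Let $R\to\infty$, using \eqref{IR} and the Arzel\`a--Ascoli theorem. This gives a solution satisfying \eqref{symb}. Uniqueness follows from the maximum principle.
\end{proof}

We use \eqref{symb} only for $n$ bounded in terms of $d$ and $s$. The unitary $\mathcal T_{\xi,y}$ shifts positions by $|y|$ and momenta by $\lambda^2|\xi|$. Thus, for $b=a_T$ or a translate of it in $p$,
\begin{equation}\label{prod}
\Op(b)\Op(g)=\Op(bg)+\Oq(\lambda^2\|\nabla g\|_\infty)\quad\text{if $g=g(X)$ or $g=g(p)$}.
\end{equation}
Also, for a symbol $\mu(X,p)=\int e^{i\xi\cdot X}\mu_\xi(p)\,d\xi$, one has $\Op(\mu)=\int e^{i\lambda^2\xi\cdot x/2}\mu_\xi(p)e^{i\lambda^2\xi\cdot x/2}d\xi$, so that
\begin{equation}\label{opnorm}
\|\Op(\mu)\|\leq\int\|\mu_\xi\|_\infty\,d\xi\,.
\end{equation}

\subsection{Localization in energy and space}
Let $H',H''$ be self-adjoint and $Y$ bounded. Let $J$ be a compact interval and $J^*$ a closed set disjoint from $J$. Then
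\begin{equation}\label{sep}
\|\One_{J^*}(H')\,Y\,\One_J(H'')\|\leq C\|H'Y-YH''\|\,.
\end{equation}
Indeed, take $g\in\mathcal C_c^\infty$ equal to $1$ on $J$ and to $0$ on $J^*$. Fourier inversion and Duhamel's formula bound $g(H')Y-Yg(H'')$ by the right side.

\begin{Lemma}\label{energy}
Let $J\Subset J'\subset(0,\infty)$ be compact intervals, and let $H'=H_0+\lambda V'$ with $V'=V$ or $V'=U_R$. Then
\[
\big\|(1-\One_{J'}(H_0))\One_J(H')\big\|+\big\|(1-\One_{J'}(H'))\One_J(H_0)\big\|\preceq\lambda\,.
\]
\end{Lemma}
\begin{proof}
Take a smooth $g$ equal to $1$ near $J$ and supported in the interior of $J'$. Let $Y=1-g(H_0)$ for the first term and $Y=g(H_0)$ for the second. Let $\omega(p)$ equal $|p|^2/2$ on the support of $Y$, and extend it by one of the values it takes there. For $H''=\omega(p)+\lambda V'$ we have $H''Y-YH'=\lambda[V',Y]=\Oq(\lambda)$ by \eqref{Vsup}. Again by \eqref{Vsup}, the spectrum of $H''$ stays away from $J$ in the first case, and from the complement of $J'$ in the second. Apply \eqref{sep} or its adjoint.
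\end{proof}

Fix a compact interval $J_0\subset(0,\infty)$ whose interior contains $\{|p|^2/2:p\in\mathcal A\}$.

\begin{Lemma}\label{reduce}
Let $a$ be admissible, $B=\Op(a)$ and $H^\star=H_0+\lambda V^\star$. Uniformly for $T=\lambda^2t\in[0,q]$,
\begin{gather*}
e^{itH^\star}Be^{-itH^\star}=e^{itH}Be^{-itH}+\Oi\,,\\
\big\|Be^{-itH}(1-\One_{J_0}(H_0))\big\|+\big\|\Op(a_T)(1-\One_{J_0}(H_0))\big\|\preceq\lambda\,.
\end{gather*}
\end{Lemma}
\begin{proof}
The second line follows from \eqref{prod} and two applications of Lemma \ref{energy}.

For the first, let $n$ be even and $f(t)=e^{itH}f$. Since $\|\lambda V\|_{\mathcal C^n}\leq1$ w.o.p., conservation of $\|H^{n/2}f(t)\|$ gives $\|f(t)\|_{H^n}\leq C\|f\|_{H^n}$. For $h(t)=\|\vint x^nf(t)\|$, the equation and interpolation give
\[
|h'|\leq C\|\vint x^{n-1}\nabla f(t)\|\leq Ch^{1-1/n}\|f\|_{H^n}^{1/n}.
\]
Thus $h(t)\leq C(h(0)+|t|^n\|f\|_{H^n})$. The Calder\'on--Vaillancourt theorem gives $\|\vint p^nB\|\leq C$ and $\|\vint x^nB\|\leq C(L/q)^n$. As $t\leq L/q$, we obtain
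\[
\|\vint x\One_{|x|\geq L}\,e^{itH}B\|\leq CLq^{-n}.
\]
By Duhamel's formula, $e^{itH^\star}B$ equals $e^{itH}B$ times a scalar phase, up to $\Oi$. Use this identity and its adjoint.
\end{proof}

\section{Technical Lemmas: Averaging for One-Way Hamiltonians}

Given $p_0\neq0$, put $e=p_0/|p_0|$, $x_e=x\cdot e$ and
\[
\omega(p)=p_0\cdot p-\tfrac12|p_0|^2+\omega_1(p)\,,\qquad\omega_1(p)=\tfrac12|p-p_0|^2\,\chi\Big(\frac{p-p_0}{\delta_0}\Big).
\]
We choose $\delta_0$ so small that $|\nabla\omega_1|\leq|p_0|/2$. Then $\omega(p)=|p|^2/2$ on the ball $B(p_0,\delta_0)$, and
\begin{equation}\label{oneway}
\tfrac12|p_0|\leq e\cdot\nabla\omega(p)\leq\tfrac32|p_0|\qquad\text{for all }p\in\R^d.
\end{equation}
We call $\omega$ a one-way dispersion relation. Only finitely many of them will be used.

\subsection{Deterministic estimates}
\begin{Lemma}\label{causal}
Let $H'=\omega(p)+V'(x)$, where $V'$ is any bounded real function. For $y_0\in\R$, $\ell\geq1$, $n\geq1$ and $t\geq0$,
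\begin{gather}
\int_\R\big\|\One_{|x_e-y_0|\leq\ell}\,e^{-it'H'}f\big\|^2dt'\leq C\ell\,\|f\|^2,\label{slab}\\
\big\|\One_{x_e\leq y_0}\,e^{-itH'}\,\One_{x_e\geq y_0+\ell}\big\|\leq C_n\ell^{-n}.\label{noback}
\end{gather}
The constants do not depend on $V'$.
\end{Lemma}
\begin{proof}
We use a positive commutator. Let $\mu(y)=\vint{(y-y_0)/h}^{-n-1}$ and $\Phi(y)=\int_y^\infty\mu^2$, regarded as functions of $x_e$. For $h\geq1$,
\[
\big|\Phi(y)-\Phi(y')-(y'-y)\mu(y)\mu(y')\big|\leq C_nh^{-1}\vint{y-y'}^{2n+4}\mu(y)\mu(y')\,.
\]
The convolution kernel of $\omega_1(p)$ is a Schwartz function. By Schur's test,
\[
i[H',\Phi]=-\mu\,\big(e\cdot\nabla\omega(p)+O(h^{-1})\big)\,\mu\leq-c\mu^2
\]
as soon as $h\geq h_n$. Hence, for $f(t)=e^{-itH'}f$,
\[
\frac d{dt}\vint{f(t),\Phi f(t)}\leq-c\|\mu f(t)\|^2.
\]
Take $h=\max(\ell,h_n)$ and note that $\|\Phi\|_\infty\leq Ch$; this gives \eqref{slab}. Next take $h=h_n$ and $f$ supported in $\{x_e\geq y_0+\ell\}$. Then $\Phi(y_0)\|\One_{x_e\leq y_0}f(t)\|^2\leq\Phi(y_0+\ell)\|f\|^2$, which gives \eqref{noback}.
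\end{proof}

\subsection{Averaging lemma}
For operator-valued functions on an interval $I_0$, define
\begin{align*}
N(A)&=\sup_t\|A(t)\|+\sup_{I\subset I_0}|I|^{-1/2}\Big\|\int_IA(t)\,dt\Big\|\,,\\
\|\Omega\|_*&=\sup_t\|\Omega(t)\|+|I_0|^{1/2}[\Omega]\,,\qquad[\Omega]=\sup_{t\neq t'}\frac{\|\Omega(t)-\Omega(t')\|}{|t-t'|^{1/2}}\,,
\end{align*}
where $I$ ranges over intervals. Unless stated otherwise, $I_0=[-L,L]$. Lemma \ref{young} in the appendix states that
\begin{equation}\label{Y}
N(\Omega_1A\,\Omega_2)\leq C\log(2+|I_0|)\,\|\Omega_1\|_*\,N(A)\,\|\Omega_2\|_*\,.
\end{equ*}
\end{equation}
Since $\lambda\sqrt L=q$, a function that is uniformly $\Oq(\lambda y)$ has $N\preceq y$.

Let $R_0=q^{K_0}$, where $K_0=K_0(d,s)\geq1$ is fixed in the next proof, and put
\[
U=U_{R_0}\,,\qquad W=W_{R_0}\,,\qquad H_\omega=\omega(p)+\lambda U\,,\qquad A^\omega(t)=e^{itH_\omega}Ae^{-itH_\omega}.
\]

\begin{Proposition}\label{averaging}
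For each fixed $\beta\neq0$ and all $R_0\leq R\leq L$,
\begin{equation}\label{av1}
N\big((\partial^\beta U_R)^\omega\big)\preceq R^{s-1}.
\end{equation}
Moreover, $N((\nabla U)^\omega)\leq q^{-2}$ w.o.p. In particular, w.o.p.,
\begin{equation}\label{av2}
\big\|[p,e^{-itH_\omega}]\big\|\leq q^{-2}\lambda|t|^{1/2},\qquad|t|\leq2L\,.
\end{equation}
\end{Proposition}
\begin{proof}
No exponent $K$ in this proof depends on $K_0$. Let $\mathcal N=N((\nabla U)^\omega)$, which is finite. Since $\frac d{dt}p^\omega=-\lambda(\nabla U)^\omega$, we have $\|[p,e^{-itH_\omega}]\|\leq\lambda\mathcal N|t|^{1/2}$. By Fourier inversion, for $g\in\mathcal C_c^\infty$ and $|t|\le 2L$,
\begin{equation}\label{gp}
\|g(p)^\omega(t)-g(p)\|\leq C_g\,\lambda\mathcal N|t|^{1/2}.
\end{equation}

Fix $r\in[R_0,L]$ and put $F=\partial^\beta V_r$, $\ell=qr$ and $\tau=10\ell/|p_0|$. By \eqref{Vr}, $\|F\|_\infty\preceq r^{s-3/2}$. We estimate $\int_0^tF^\omega$ for $0\leq t\leq2L$; any other interval is conjugate to one of these. If $t\leq\tau$, the trivial bound is $\preceq r^{s-1}\sqrt t$. The trivial bound also handles $V_\infty$, with $r=L$. Assume then that $t>\tau$.

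\smallskip
\noindent\textit{Looking ahead.} Let $F^\tau=e^{i\tau\omega(p)}Fe^{-i\tau\omega(p)}$ and $Y=e^{-i\tau H_\omega}e^{i\tau\omega(p)}$. By \eqref{gp} with $g=\nabla\omega_1$,
\[
\|[x,Y]\|=\|x^\omega(\tau)-x-\tau\nabla\omega(p)\|\leq C\lambda\mathcal N\tau^{3/2}.
\]
Lemma \ref{comm} and \eqref{Vr} give
\[
\|F^\omega(\tau)-F^\tau\|=\|[F,Y]\|\preceq r^{s-1}\lambda\mathcal N.
\]
Shifting the interval of integration by $\tau$ costs $2\tau\|F\|_\infty\preceq r^{s-1}\sqrt t$. Since $\lambda t\preceq\sqrt t$, we obtain
\begin{equation}\label{ahead}
\int_0^tF^\omega(t')\,dt'=\int_0^t(F^\tau)^\omega(t')\,dt'+\Oq\big(r^{s-1}(1+\mathcal N)\sqrt t\,\big)\,.
\end{equation}

\smallskip
\noindent\textit{The martingale.} Let $V_{r,j}$ be the part of $V_r$ generated by the noise in the slab $\{j\ell\leq w\cdot e<(j+1)\ell\}$, and let $F_j=\partial^\beta V_{r,j}$. These functions obey the same bounds as $V_r$ and $F$. Only polynomially many are nonzero, and they are supported in $\{(j-1)\ell\leq x_e\leq(j+2)\ell\}$.

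By \eqref{oneway} and non-stationary phase in the variable $p\cdot e$, the operator $e^{-i\tau\omega(p)}$ increases $x_e$ by an amount in $[4\ell,16\ell]$, up to $O(\ell^{-n})$ in norm for every $n$. Thus
\[
F_j^\tau=\One_{\Sigma_j}F_j^\tau\One_{\Sigma_j}+\Oi\,,\qquad\Sigma_j=\{(j-17)\ell\leq x_e\leq(j-2)\ell\}\,.
\]
Let $H^{(j)}=H_\omega-\lambda\sum_{i\geq j}V_{r,i}$. The removed potential lies ahead of $\Sigma_j$, at distance at least $\ell$. Duhamel's formula and \eqref{noback} give
\[
\One_{\Sigma_j}\big(e^{-it'H_\omega}-e^{-it'H^{(j)}}\big)=\Oi\,,\qquad0\leq t'\leq t\,.
\]
Define $\mathcal K_j:L^2\to L^2([0,t];L^2)$ by $\mathcal K_jf=\One_{\Sigma_j}e^{-it'H_\omega}f$, and set
\[
Z_j=\int_0^te^{it'H^{(j)}}F_j^\tau e^{-it'H^{(j)}}dt'.
\]
Up to $\Oi$, the operator $Z_j$ equals both $\int_0^t(F_j^\tau)^\omega$ and $\mathcal K_j^*F_j^\tau\mathcal K_j$. Now $\|\mathcal K_j\|^2\leq C\ell$ by \eqref{slab}, and $\sum_j\mathcal K_j^*\mathcal K_j\leq Ct$ because the $\Sigma_j$ have bounded overlap. Therefore
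\begin{equation}\label{sq}
\Big\|\sum_jZ_j^2\Big\|\leq C\ell t\max_j\|F_j\|_\infty^2+\Oi\preceq r^{2s-2}t\,.
\end{equation}
The operator $H^{(j)}$ depends only on the other scales and on the slabs $i<j$. Hence the $Z_j$ are martingale differences.

They are not compact, so we subtract the multiplication operators
\[
Z_j^0=\int_0^tF_j\big(x+(t'+\tau)p_0\big)\,dt'.
\]
These are the operators $Z_j$ corresponding to $\omega_1=0$. They also satisfy \eqref{sq}, since a line of direction $p_0$ spends a time $O(\ell)$ in each slab. At each point $x$ the $Z_j^0(x)$ are independent centered Gaussians with total variance $\preceq r^{2s-2}t$. Consequently $\sum_jZ_j^0\preceq r^{s-1}\sqrt t$.

For any $H'$ as in Lemma \ref{causal} and any function $f$, Duhamel's formula gives the Hilbert--Schmidt bound
\[
\|e^{it'H'}f(x)e^{-it'H'}-f(x+t'p_0)\|_{HS}\leq|t'|\sup_y\|[\omega_1(p),f(x+y)]\|_{HS}\leq C|t'|\,\|f\|\,.
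\]
Apply it with $H'=\omega(p)$ and then with $H'=H^{(j)}$. It shows that the martingale differences $Z_j-Z_j^0$ have polynomially bounded Hilbert--Schmidt norms. Their square function is controlled by \eqref{sq}, as $(Z_j-Z_j^0)^2\leq2Z_j^2+2(Z_j^0)^2$. The noncommutative martingale inequality (Appendix \ref{quoted}) yields $\sum_j(Z_j-Z_j^0)\preceq r^{s-1}\sqrt t$.

\smallskip
\noindent\textit{Conclusion of the proof.} Together with \eqref{ahead}, this proves
\[
N\big((\partial^\beta V_r)^\omega\big)\preceq r^{s-1}(1+\mathcal N)\,.
\]
Take $|\beta|=1$ and sum over $r\geq R_0$, which is possible because $s<1$. We get $\mathcal N\leq q^KR_0^{s-1}(1+\mathcal N)$ w.o.p. Choose $K_0$ with $K_0(1-s)\geq K+3$. Then $\mathcal N\leq q^{-2}$ w.o.p., and summing over $r\geq R$ gives \eqref{av1}.
\end{proof}

\section{A Priori Estimates: Local Decay and Averaging}

\subsection{From one-way Hamiltonians to the smooth medium}
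Let $H_U=H_0+\lambda U$. This Hamiltonian hardly changes the momentum, so it cannot distinguish $|p|^2/2$ from $\omega(p)$.

\begin{Lemma}\label{compare}
Let $Q$ be compact and $Q'$ open, with $Q\subset Q'\subset B(p_0,\delta_0)$. Uniformly for $|t|\leq L$, the three operators
\[
e^{-itH_U}\One_Q(p)\,,\qquad e^{-itH_\omega}\One_Q(p)\,,\qquad\One_{Q'}(p)\,e^{-itH_\omega}\One_Q(p)
\]
differ by $\Oi$.
\end{Lemma}
\begin{proof}
Take $P_1,\dots,P_n\in\mathcal C_c^\infty(Q')$, regarded as functions of $p$, with $P_1=1$ near $Q$ and $P_j=1$ near the support of $P_{j-1}$. Put $\Omega_j(t)=(1-P_j)^\omega(t)\One_Q(p)$, so that $\Omega_j(0)=0$.

Let $A_j=-\frac d{dt}P_j^\omega=-i\lambda[U,P_j]^\omega$. By \eqref{gp} and Proposition \ref{averaging}, $\sqrt L\,N(A_j)\leq Cq^{-1}$ w.o.p. In particular $\|\Omega_1\|_*\leq C$. By \eqref{plocal},
\[
[U,P_j]P_{j-1}=(1-P_j)UP_{j-1}=\Oi\,.
\]
Hence $\Omega_j'=A_j\Omega_{j-1}+\Oi$ for $j\geq2$, and \eqref{Y} gives
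\[
\|\Omega_j\|_*\leq Cq^{-1}\log L\,\|\Omega_{j-1}\|_*+\Oi\,.
\]
Thus $\Omega_{n-1}$ and $\Omega_n$ are $O(q^{1-n/2})$. Since $\omega(p)P_n=H_0P_n$, we have
\[
(i\partial_t-H_U)P_ne^{-itH_\omega}\One_Q(p)=\lambda[P_n,U]e^{-itH_\omega}\One_Q(p)=O(q^{1-n/2})\,.
\]
Duhamel's formula finishes the proof, as $n$ is arbitrary.
\end{proof}

\subsection{From the smooth medium to the full medium}
\begin{Proposition}\label{transfer}
Let $J\subset(0,\infty)$ be a compact interval and $\Pi=\One_J(H)$.

\noindent(a) Simultaneously for all balls $\mathcal B$ of radius $\ell\geq1$ and all $f\in L^2$,
\begin{equation}\label{decay}
\int_{-L}^L\|\One_{\mathcal B}\,e^{-itH}\Pi f\|^2\,dt\preceq\ell\,\|f\|^2.
\end{equation}
(b) Let $A(t)$ be random bounded operators, and let $y\geq\lambda^C$. Suppose that
\begin{itemize}
\item[(i)] $N(e^{itH_\omega}A(t)e^{-itH_\omega})\preceq y$ for each one-way dispersion relation $\omega$;
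\item[(ii)] $\sup_t\|\One_{Q'}(p)A(t)\One_Q(p)\|\preceq\lambda y$ for fixed sets $Q,Q'$ at positive distance.
\end{itemize}
Then $N\big(\Pi e^{itH}A(t)e^{-itH}\Pi\big)\preceq y$.
\end{Proposition}
\begin{proof}
Take a compact interval $J'\subset(0,\infty)$ with $J\Subset J'$, and put $\Pi_U=\One_{J'}(H_U)$. We first prove both statements for $(H_U,\Pi_U)$ in place of $(H,\Pi)$.

By Lemma \ref{energy}, $\Pi_U=\sum_Q\One_Q(p)\Pi_U+\Oq(\lambda)$. The sum is finite, and each $Q$ is a compact subset of a ball $B(p_0,\delta_0)$. Lemma \ref{compare} and \eqref{slab} give (a), the error contributing $\Oq(\lambda^2L)=\Oq(1)$. For (b), apply Lemma \ref{compare} to $e^{-itH_U}\One_Q(p)$, then use (ii), and apply Lemma \ref{compare} again on a slightly larger set. The result is
\[
e^{itH_U}A(t)e^{-itH_U}\One_Q(p)=e^{itH_\omega}A(t)e^{-itH_\omega}\One_Q(p)+\Oq(\lambda y)\,,
\]
and (b) follows from (i).

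\smallskip
\noindent\textit{The small scales.} Let $\mathbf W(t)=\Pi_Ue^{itH_U}We^{-itH_U}\Pi_U$. We claim that $N(\mathbf W)\preceq1$. Condition on $U$ and fix an interval $I$. Then $\int_I\mathbf W$ is a Gaussian integral with coefficients
\[
Z_\alpha=\mathcal K_\alpha^*\zeta_\alpha\mathcal K_\alpha\,,\qquad\mathcal K_\alpha f=\One_{\operatorname{supp}\zeta_\alpha}e^{-itH_U}\Pi_Uf\in L^2(I;L^2)\,.
\]
The supports have radius at most $qR_0\preceq1$. Hence $\|\mathcal K_\alpha\|\preceq1$ by what was just proved, and $\int_{R_0}\mathcal K_\alpha^*\mathcal K_\alpha\,d\alpha\preceq|I|$. It follows that $\int_{R_0}Z_\alpha^2\,d\alpha\preceq|I|$.

When $\|\lambda U\|_\infty\leq1$, the Feynman--Kac formula and $\Pi_U\leq Ce^{-H_U}$ give $\|\zeta_\alpha\Pi_U\|_{HS}\leq C\|\zeta_\alpha\|$. So the trace of $\int_{R_0} Z_\alpha^2\,d\alpha$ is polynomially bounded. The claim follows from the noncommutative Khintchine inequality (Appendix \ref{quoted}).

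\smallskip
\noindent\textit{The interaction picture.} Let $\Omega(t)=\Pi_Ue^{itH_U}e^{-itH}\Pi$. By \eqref{sep}, $(1-\Pi_U)\Pi=\Oq(\lambda)$. Therefore
\begin{equation}\label{inter}
e^{-itH}\Pi=e^{-itH_U}\Omega(t)+\Oq(\lambda)\,,\qquad\Omega'=-i\lambda\mathbf W\Omega+\Oq(\lambda^2)\,.
\end{equation}
Take $h=q^K\lambda$ such that, w.o.p., $\lambda N(\mathbf W)\leq h$ and the last error is at most $h^2$. On any subinterval $I_0$ of length $(qh)^{-2}$, inequality \eqref{Y} and $\|\Omega(t)\|\leq1$ give
\[
[\Omega]\leq Ch\log L\,\big(1+(qh)^{-1}[\Omega]\big)+h\,.
\]
Thus $[\Omega]\leq qh$ on $I_0$. For longer time differences use $\|\Omega(t)\|\leq1$. We conclude that $\|\Omega\|_*\preceq1$ on $[-L,L]$. Statement (b) now follows from \eqref{inter} and \eqref{Y}.

For (a), divide $[-L,L]$ into $2^k$ equal intervals, and let $\Omega_k$ be the step function obtained by freezing $\Omega$ at their left endpoints. On each interval, $\Omega_k-\Omega_{k-1}$ is constant, has norm $\preceq2^{-k/2}$, and has range in that of $\Pi_U$. Applying (a) for $H_U$ on each of the $2^k$ intervals gives
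\[
\int_{-L}^L\|\One_{\mathcal B}\,e^{-itH_U}(\Omega_k-\Omega_{k-1})(t)f\|^2\,dt\preceq\ell\|f\|^2.
\]
The same bound holds for $\Omega_0$. After $O(\log L)$ steps we have $\Omega-\Omega_k=\Oq(\lambda)$, and \eqref{decay} follows.
\end{proof}

\subsection{From time averages to spectral bounds}
Let $E$ range over a compact subset of $(0,\infty)$, and write
\[
\Pi_\delta=\One_{[E-\delta,E+\delta]}(H)\,,\qquad G(z)=(H-z)^{-1},\qquad m=m_{x_0}=\vint{x-x_0}^{-1}.
\]
With $Q$ running over the unit lattice cubes, put
\[
\tn f_n=\Big(\sum_Q\|f\|_{L^2(Q)}^n\Big)^{1/n}.
\]
For a function of $(t,x)$ we use the same notation with $L^2([0,L]\times Q)$. Note that $\tn f_n\leq\min(\|f\|,\|f\|_{L^n})$ for $n\geq2$. Since $|\zeta_\alpha|\leq C$ and $\zeta_\alpha$ is supported in a ball of radius $qr$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{four}
\Big(\int_R|\vint{f,\zeta_\alpha g}|^2\,d\alpha\Big)^{1/2}\preceq R^K\,\tn f_4\,\tn g_4\,.
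\end{equation}
This also holds for functions of $(t,x)$, with the inner product of $L^2([0,L]\times\R^d)$.

\begin{Proposition}\label{spectral}
Simultaneously for all $E$, $x_0$, $\delta\geq1/L$, $R\in[R_0,L]$ and balls $\mathcal B$ of radius $\ell\geq1$,
\begin{equation}\label{sp1}
\|\One_{\mathcal B}\Pi_\delta\|\preceq(\ell\delta)^{1/2},\qquad\|m\Pi_\delta\|\preceq\delta^{1/2},\qquad\|\Pi_\delta\nabla U_R\Pi_\delta\|\preceq R^{s-1}\delta^{1/2}.
\end{equation}
If in addition $\delta\leq1/\rho$, then
\begin{equation}\label{sp2}
\tn{\Pi_\delta f}_4\preceq\rho^{-1/8}\delta^{1/4}\|f\|\,.
\end{equation}
\end{Proposition}
\begin{proof}
The bounds \eqref{sp1} are trivial for $\delta\geq c$, so we may assume that the window lies in a fixed $J$. Take a Schwartz function $\vartheta$ with $\int\vartheta(t)e^{it\omega}dt=1$ for $|\omega|\leq2$. Then
\[
\Pi_\delta=\int\delta\vartheta(\delta t)e^{it(E-H)}\Pi_\delta\,dt\,,\qquad\Pi_\delta F\Pi_\delta=\int\delta\vartheta(\delta t)\,\Pi_\delta e^{itH}Fe^{-itH}\Pi_\delta\,dt\,.
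\]
Split the line into intervals of length $1/\delta$. In the first formula use the Cauchy--Schwarz inequality and \eqref{decay} on each interval. This gives the first bound, and the second follows by summing over dyadic balls. In the second formula take $F=\nabla U_R$, integrate by parts in $t$, and use Proposition \ref{transfer}(b). Its hypotheses are \eqref{av1} and \eqref{plocal}. This gives the third bound.

For \eqref{sp2}, the Tomas--Stein estimate \eqref{TS} and a dyadic decomposition in $|H_0-E|$ give
\begin{equation}\label{six}
\tn g_6\leq C\rho^{-1/2}\big(\|g\|+\rho\|(H_0-E)g\|\big)\,.
\end{equation}
Let $f=\Pi_\delta f$ have unit norm. Then $f'=\rho(H-E)f$ lies in the range of $\Pi_\delta$ and has norm at most $1$. Take balls $\mathcal B_j$ of radius $\rho$, with bounded overlap, such that each unit cube lies in one of them. Put
\[
M_j=\|f\|_{L^2(3\mathcal B_j)}+\|f'\|_{L^2(3\mathcal B_j)}\,.
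\]
Then $\sum_jM_j^2\leq C$, and $\max_jM_j^2\preceq\rho\delta$ by \eqref{sp1}.

Let $f_j$ be $f$ multiplied by the rescaled cutoff $\chi$ that equals $1$ on $\mathcal B_j$. Caccioppoli's inequality gives $\|\nabla f\|_{L^2(2\mathcal B_j)}\leq CM_j$. With \eqref{Vsup}, it follows that $\rho\|(H_0-E)f_j\|\leq CM_j$. By H\"older's inequality and \eqref{six},
\[
\tn f_4^4\leq\sum_j\|f_j\|\,\tn{f_j}_6^3\leq C\rho^{-3/2}\sum_jM_j^4\preceq\rho^{-1/2}\delta\,.\qedhere
\]
\end{proof}

\begin{Corollary}\label{resolvent}
Let $z=E+i\eta$ with $1/L\leq\eta\leq1$, and let $G$ stand for $G(z)$ or $G(z)^*$. Then
\begin{gather}
\|mGm\|\preceq1\,,\qquad\|Gm\|\preceq\eta^{-1/2},\qquad\|mG\,\nabla U_R\,G\|\preceq R^{s-1}\eta^{-1},\label{res1}\\
\tn{Gmf}_4\preceq\rho^{-1/8}\lambda^{-1/2}\|f\|\,,\qquad\tn{e^{-itH}\Pi f}_4\preceq\rho^{-1/8}\lambda^{-1/2}\|f\|\,.\label{res2}
\end{gather}
\end{Corollary}
\begin{proof}
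Write $G=\sum_\delta G_\delta$ over dyadic $\delta\in[\eta,1]$, where $G_\delta$ is the part on which $|H-z|\sim\delta$. The last piece contains the rest of the spectrum. By \eqref{sp1}, $\|mG_\delta m\|\preceq1$ and $\|G_\delta m\|\preceq\delta^{-1/2}$. Moreover,
\[
\|mG_\delta\nabla U_RG_{\delta'}\|\preceq\delta^{-1/2}\,R^{s-1}\max(\delta,\delta')^{1/2}\,\delta'^{-1}\leq R^{s-1}\eta^{-1}.
\]
This proves \eqref{res1}. By \eqref{sp2}, each piece with $\delta\leq c/\rho$ contributes $\Oq(\rho^{-1/8}\delta^{-1/4})$ to the first bound in \eqref{res2}. The sum of the remaining pieces has operator norm at most $C\rho\leq C\rho^{-1/8}\lambda^{-1/2}$.

For the last bound, split $e^{-itH}\Pi f=\sum_jf_j(t)$ according to spectral windows of length $1/L$. Take a Schwartz function $\vartheta$ with compactly supported Fourier transform and $\vartheta\geq1$ on $[0,1]$. The time frequencies of the functions $\vartheta(t/L)f_j(t)$ have bounded overlap. Plancherel's theorem on each cube, Minkowski's inequality and \eqref{sp2} give
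\[
\tn{e^{-itH}\Pi f}_4^2\leq C\sum_j\int\vartheta(t/L)^2\,\tn{f_j(t)}_4^2\,dt\preceq\rho^{-1/4}L^{1/2}\|f\|^2.\qedhere
\]
\end{proof}

\section{Loss of Memory}

The next proposition says that damping the evolution at time $\rho$ hardly changes the propagator from a point to itself. In other words, later returns are negligible.

\begin{Proposition}\label{memory}
Let $\Delta G(E)=G(E+iL^{-1})-G(E+iL^{-1}+i\rho^{-1})$, and let $J_1\subset(0,\infty)$ be compact. There is $\gamma_0=\gamma_0(d,s)\in(0,(1-s)/16]$ such that, for small $\kappa$,
\begin{align}
\sup_{E\in J_1}\ \sup_{|x_0|\leq4qL}\|m^2\,\Delta G(E)\,m^2\|&\preceq\lambda^{\gamma_0},\label{mem1}\\
\sup_{E\in\R}\ \sup_{x_0}\|m\,\Delta G(E)\,m\|&\preceq\lambda^{\gamma_0-2}.\label{mem2}
\end{align}
\end{Proposition}
\begin{proof}
We begin with \eqref{mem2}. Let $f$ be a unit vector in the range of $\One_{|H-E|\leq1/\rho}$. By \eqref{Vsup}, $\|(H_0-E)f\|\leq2/\rho$. The part of $f$ on which $|H_0-E|>\rho^{-1/2}$ therefore has norm at most $2\rho^{-1/2}$. The Fourier support of the other part meets each line parallel to the $p_1$-axis in a set of measure $O(\rho^{-1/4})$. Since $m\leq\vint{x_1-x_{0,1}}^{-1}\in L^2(dx_1)$, we obtain $\|mf\|\leq C\rho^{-1/8}$. Hence $\|m\Delta Gm\|\leq C(\rho^{-1/4}L+\rho)$, which gives \eqref{mem2}.

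For \eqref{mem1}, fix $E$ and $x_0$, and write $\mathsf x=x-x_0$ and $G=G(z)$, where $z=E+i\eta$ and $1/L\leq\eta\leq2/\rho$.

\smallskip
\noindent\textit{Reduction to matrix elements.} The identity $G=(H_0+1)^{-1}(1+(z+1-\lambda V)G)$ and \eqref{res1} give $\|\vint p\,mGm\|\preceq1$. With $\mathcal H=1+|p|^2+|\mathsf x|^2$, it follows that $\|\mathcal H^{1/2}m^2Gm^2\|\preceq1$, and likewise for $G^*$. The oscillator $\mathcal H$ has $O(M^d)$ eigenvalues below $M$. Thus
\begin{equation}\label{herm}
\|m^2\Delta G\,m^2\|\preceq M^{-1/2}+M^d\max_{f,g}|\vint{f,\Delta G\,g}|\,,
\end{equation}
where $f$ and $g$ range over the functions $m^2h$, with $h$ a normalized Hermite function of eigenvalue at most $M$. Fix such $f,g$ and $R\in[R_0,\rho]$, and let $Y(z)=\vint{f,G(z)g}$.

\smallskip
\noindent\textit{Concentration.} The derivative of $Y$ with respect to the noise at $\alpha$ is $-\lambda\vint{G^*f,\zeta_\alpha Gg}$. The Gaussian Poincar\'e inequality \eqref{poinc}, together with \eqref{four} and \eqref{res2}, gives
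\begin{equation}\label{conc}
Y-\E_RY\preceq R^K\rho^{-1/4}.
\end{equation}

\smallskip
\noindent\textit{The virial identity.} Let $A=\mathsf x\cdot\nabla+d/2$. Then $[H,A]=2H-\lambda(2V+\mathsf x\cdot\nabla V)$. Multiplying by $G$ on both sides gives, on Schwartz functions,
\begin{equation}\label{virial}
2zG^2=AG-GA-2G+2\lambda GVG+\lambda G(\mathsf x\cdot\nabla U_R)G+\lambda G(\mathsf x\cdot\nabla W_R)G\,.
\end{equation}
We estimate the matrix element of each term between $f$ and $g$, using \eqref{res1}. The first three terms give $\Oq(M^{1/2})$, because $\|m^{-1}Af\|+\|m^{-1}Ag\|\leq CM^{1/2}$. The fourth gives $\Oq(\rho^{-4}\eta^{-1})$ by \eqref{Vsup}.

For the fifth, commute $\mathsf x$ through $G$:
\[
\mathsf xGg=G(\mathsf xg-ipGg)\,,\qquad\|\mathsf xg\|+\|pGg\|\preceq\eta^{-1/2}.
\]
The contribution is $\Oq(\lambda R^{s-1}\eta^{-3/2})=\Oq(R^{s-1}\eta^{-1})$.

For the sixth, Gaussian integration by parts gives
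\[
\E_R\vint{f,\lambda G(\mathsf x\cdot\nabla W_R)Gg}=-\lambda^2\,\E_R\vint{f,G\mathcal MGg}\,,
\]
where
\[
\mathcal M=\int_R\big(\zeta_\alpha G(\mathsf x\cdot\nabla\zeta_\alpha)+(\mathsf x\cdot\nabla\zeta_\alpha)G\zeta_\alpha\big)\,d\alpha\,.
\]
Put $\varphi=\tilde\zeta_r(x-w)$, $\varphi'=(x-w)\cdot\nabla_x\varphi$ and $\chi_L(w)=\chi(w/(2qL))$. Then $\mathsf x\cdot\nabla_x\varphi=\varphi'-(w-x_0)\cdot\nabla_w\varphi$. An integration by parts in $w$ removes the large factor $w-x_0$:
\[
\mathcal M=\int_R\Big(\chi_L^2\,(\varphi G\varphi'+\varphi'G\varphi)+\operatorname{div}_w\big((w-x_0)\chi_L^2\big)\,\varphi G\varphi\Big)\,d\alpha\,.
\]
The divergence is bounded, since $|x_0|\leq4qL$. By \eqref{res1} the integrand has norm $\preceq R^K$, and it acts only on the ball $B(w,qR)$. Hence $\|\mathcal M\|\preceq R^K$, and the sixth term contributes $\Oq(\lambda^2R^K\eta^{-1})$.

\smallskip
\noindent\textit{Conclusion of the proof.} Since $Y'=\vint{f,G^2g}$ and $|z|\geq c$, we have shown that
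\[
\E_RY'(E+i\eta)\preceq M^{1/2}+\eta^{-1}\big(\rho^{-4}+R^{s-1}+\lambda^2R^K\big)\,.
\]
Integrate over $1/L\leq\eta\leq1/L+1/\rho$, and use \eqref{conc} at both endpoints. By \eqref{herm},
\[
\|m^2\Delta G\,m^2\|\preceq M^{-1/2}+M^d\big(M^{1/2}\rho^{-1}+R^{s-1}+R^K\rho^{-1/4}\big)\,.
\]
Choose $R=\rho^{1/(8K)}$, which exceeds $R_0$ when $\kappa$ is small. Then choose for $M$ a sufficiently small power of $R$. This proves \eqref{mem1}.
\end{proof}

\section{Kinetic Limit and Diffusion}

\begin{Proposition}\label{kinetic}
There is $\gamma=\gamma(d,s)>0$ such that the following holds for small $\kappa$. Let $a$ be admissible, $T\leq q$ and $t_*=T/\lambda^2$. Let $\psi(t)=e^{-itH}\psi_o$, where $\psi_o=\One_{J_0}(H_0)\psi_o$ is deterministic and $\|\psi_o\|\leq1$. Then
\[
Z:=\vint{\psi(t_*),\Op(a)\psi(t_*)}-\vint{\psi_o,\Op(a_T)\psi_o}\preceq\lambda^\gamma.
\]
\end{Proposition}
\begin{proof}
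Fix compact intervals $J_0\Subset J\Subset J_1\subset(0,\infty)$ and put $\Pi=\One_J(H)$. By Lemma \ref{energy} and \eqref{prod},
\begin{equation}\label{off}
\|(1-\Pi)\psi_o\|+\|(1-\Pi)\Op(a)\|\preceq\lambda\,.
\end{equation}
Let $R=\lambda^{-\gamma_1}$, where $\gamma_1=\gamma_1(d,s)>0$ is chosen at the end. No exponent in the factors $R^K$ below depends on $\gamma_1$.

Put $b=b_t=a_{T-\lambda^2t}$ and $B(t)=\Op(b_t)$ on $[0,t_*]$, and extend $B$ by constants outside this interval. For the Weyl quantization, $i[H_0,B]=\lambda^2\Op(p\cdot\nabla_Xb)$. Therefore \eqref{dualeq} gives
\begin{align*}
Z&=\lambda\int_0^{t_*}\!\vint{\psi,i[U_R,B]\psi}\,dt+\lambda\int_0^{t_*}\!\vint{\psi,i[W_R,B]\psi}\,dt-\lambda^2\int_0^{t_*}\!\vint{\psi,\Op(\I(b))\psi}\,dt\\
&=:Z_1+Z_2-Z_3\,.
\end{align*}

\smallskip
\noindent\textit{Estimating the term $Z_1$.} We have $[U_R,\mathcal T_{\xi,y}]=(U_R(x)-U_R(x+y))\mathcal T_{\xi,y}$. Choose $n$ with $\gamma_1(n-1)\geq2$. By Taylor's formula, \eqref{Vr} and \eqref{symb},
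\[
[U_R,B]=-\sum_{1\leq|\beta|<n}\frac{\partial^\beta U_R}{\beta!}\,B_\beta+\Oq(\lambda^2)\,,\qquad B_\beta=\iint y^\beta\,\hat b\,\mathcal T_{\xi,y}\,d\xi\,dy\,.
\]
Since $\|[x,e^{-itH_\omega}]\|\leq C|t|$, estimate \eqref{av2} gives
\[
\|[\mathcal T_{\xi,y},e^{-itH_\omega}]\|\leq C\big(\lambda^2|\xi|\,|t|+\lambda|y|\,|t|^{1/2}\big)\,.
\]
With \eqref{symb}, this yields $\|e^{itH_\omega}B_\beta(t)e^{-itH_\omega}\|_*\preceq1$. By \eqref{av1} and \eqref{Y}, the operator $\partial^\beta U_R\,B_\beta(t)$ satisfies hypothesis (i) of Proposition \ref{transfer} with $y=R^{s-1}$. Hypothesis (ii) follows from \eqref{plocal} and \eqref{symb}, because $\mathcal T_{\xi,y}$ shifts momenta by $\lambda^2|\xi|$. Using \eqref{off} to insert $\Pi$, we conclude that
\begin{equation}\label{Z1}
Z_1\preceq\lambda\sqrt L\,R^{s-1}+\lambda^3L\preceq R^{s-1}.
\end{equation}

\smallskip
\noindent\textit{Self-averaging.} The derivative of $\psi(t)$ with respect to the noise at $\alpha$ is
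\begin{equation}\label{Dpsi}
D_\alpha\psi(t)=-i\lambda\int_0^te^{-i(t-t')H}\zeta_\alpha\psi(t')\,dt'.
\end{equation}
Hence
\[
D_\alpha Z=2\lambda\operatorname{Im}\int_0^{t_*}\vint{\phi(t),\zeta_\alpha\psi(t)}\,dt\,,\qquad\phi(t)=e^{-i(t-t_*)H}\Op(a)\psi(t_*)\,.
\]
By \eqref{res2} and \eqref{off}, both $\tn\phi_4$ and $\tn\psi_4$ are $\preceq\rho^{-1/8}\lambda^{-1/2}$. Then \eqref{four} and \eqref{poinc} give
\begin{equation}\label{self}
Z-\E_RZ\preceq R^K\rho^{-1/4}.
\end{equation}

\smallskip
\noindent\textit{Removing the memory from $Z_2$.} Let $A_\alpha(t)=i[\zeta_\alpha,B(t)]$, which is self-adjoint. Gaussian integration by parts and \eqref{Dpsi} give the exact identity
\begin{equation}\label{ibp}
\E_RZ_2=2\lambda^2\,\E_R\operatorname{Im}\int_R\int_0^{t_*}\!\!\int_0^t\big\langle A_\alpha(t)\psi(t),e^{-i(t-t')H}\zeta_\alpha\psi(t')\big\rangle\,dt'\,dt\,d\alpha\,.
\end{equation}
We claim that inserting the factor $e^{-(t-t')/\rho}$ in the integrand changes \eqref{ibp} by $\Oq(R^K\lambda^{\gamma_0})$. For $\alpha=(r,w)$, put
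\[
f_\alpha(t)=\One_{[0,t_*]}e^{t/L}m_w^{-2}A_\alpha(t)\psi(t)\,,\qquad g_\alpha(t)=\One_{[0,t_*]}e^{-t/L}m_w^{-2}\zeta_\alpha\psi(t)\,,
\]
and $\hat f_\alpha(E)=\int e^{iEt}f_\alpha(t)\,dt$. By Plancherel's theorem, the change is at most
\begin{equation}\label{planch}
C\lambda^2\,\E_R\int_R\int_\R\|\hat f_\alpha(E)\|\,\|m_w^2\,\Delta G(E)\,m_w^2\|\,\|\hat g_\alpha(E)\|\,dE\,d\alpha\,.
\end{equation}
Only $|w|\leq4qL$ contributes.

Write $(f_\alpha(t))_\alpha=\mathcal F(t)\psi(t)$, where $\mathcal F(t):L^2\to L^2(d\alpha;L^2)$. By \eqref{weyl}, \eqref{symb} and Minkowski's inequality, both the supremum and the total variation in $t$ of $\mathcal F$ are $\preceq R^K$. The same is true of the operator that defines $g_\alpha$. Thus $\hat f$ and $\hat g$ have norm $\preceq R^K\sqrt L$ in $L^2(dE\,d\alpha;L^2)$. By \eqref{mem1}, the energies $E\in J_1$ contribute $\Oq(R^K\lambda^{\gamma_0})$ to \eqref{planch}.

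On $\{E\notin J_1\}$ these norms are only $\preceq R^K$. For the component $(1-\Pi)\psi$, this follows from \eqref{off}. For the component $\Pi\psi$, an integration by parts in $t$ bounds the transform by $\Oq(R^K/\operatorname{dist}(E,J))$. By \eqref{mem2}, these energies also contribute $\Oq(R^K\lambda^{\gamma_0})$. The claim is proved.

\smallskip
\noindent\textit{The golden rule.} In the damped integral write $\tau=t-t'$. We make three replacements.
\begin{itemize}
\item Replace $e^{-i\tau H}$ by $e^{-i\tau H_0}$, and $\psi(t-\tau)$ by $e^{i\tau H_0}\psi(t)$. By \eqref{Vsup}, the cost is $\Oq(R^K\rho^{-2})$.
\item Extend the integral to all $\tau>0$. The cost is $\Oq(R^K\lambda^2\rho^2)$.
\item Replace $\zeta_\alpha$ by $\zeta_r(x-w)$. Removing the cutoff in $\tilde\zeta_r$ costs $\Oi$. Removing the cutoff in $w$ costs $\Oq(R^K\lambda^2\rho)$, because $B\One_{|x|\geq L}=\Oq(\lambda^2)$ by \eqref{prod} and Lemma \ref{dual}.
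\end{itemize}
Now use the identities
\begin{gather*}
\int_R\zeta_r(x-w)\zeta_r(x'-w)\,d\alpha=\int S_R(k)\,e^{-ik\cdot x}e^{ik\cdot x'}\,dk\,,\\
e^{-i\tau H_0}e^{ik\cdot x}e^{i\tau H_0}=e^{ik\cdot x}e^{-i\tau\varepsilon_k(p)},\qquad\varepsilon_k(p)=\tfrac12|p+k|^2-\tfrac12|p|^2,\\
[e^{-ik\cdot x},B]\,e^{ik\cdot x}=\Op(b^k-b)\,,\qquad b^k(X,p)=b(X,p+k)\,.
\end{gather*}
They show that, up to $\Oq(R^K\lambda^{\gamma_0})$,
\[
\E_RZ_2=2\lambda^2\,\E_R\operatorname{Re}\int_0^{t_*}\Big\langle\psi,\int S_R(k)\Op(b^k-b)\,\frac{dk}{\rho^{-1}+i\varepsilon_k(p)}\,\psi\Big\rangle\,dt\,.
\]
By \eqref{prod}, the last factor can be moved inside the symbol at a cost $\Oq(R^K\lambda^2\rho^2)$. Taking the real part, we obtain $\lambda^2\,\E_R\int_0^{t_*}\vint{\psi,\Op(\I_{R,\rho}(b))\psi}\,dt$, where
\[
\I_{R,\rho}(f)(p)=\int S_R(k)\,\big(f(p+k)-f(p)\big)\,\frac{2\rho^{-1}}{\rho^{-2}+\varepsilon_k(p)^2}\,dk\,.
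\]

For $f(p)$ supported in $\mathcal A$, consider
\[
h(E)=\int S_R(p'-p)\big(f(p')-f(p)\big)\,\delta\big(\tfrac12|p'|^2-E\big)\,dp'.
\]
Then $\I_R(f)(p)=2\pi h(|p|^2/2)$, while $\I_{R,\rho}(f)(p)$ is $2\pi$ times the Poisson integral of $h$ at the point $|p|^2/2$ and height $1/\rho$. The shell $\mathcal A$ avoids the origin, so for all $p$ and $E$,
\[
|h(E)-h(|p|^2/2)|\leq CR^K\|f\|_{\mathcal C^1}\min\big(1,\big|E-|p|^2/2\big|\big)\,.
\]
Together with \eqref{IR}, this gives
\[
\|\I_{R,\rho}(f)-\I(f)\|_\infty\leq C\big(R^K\rho^{-1}\log\rho+R^{2s-2}\big)\|f\|_{\mathcal C^2}\,.
\]
Apply this to the Fourier components of $b$ in $X$, and use \eqref{opnorm} and \eqref{symb}. We arrive at
\begin{equation}\label{Z2}
\E_R(Z_2-Z_3)\preceq R^K\lambda^{\gamma_0}+R^{2s-2}.
\end{equation}

\smallskip
\noindent\textit{Conclusion of the proof.} By \eqref{Z1}, \eqref{self} and \eqref{Z2},
\[
Z\preceq R^{s-1}+R^K\lambda^{\gamma_0}.
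\]
Take $\gamma_1=\gamma_0/(2K)$. Then $R\geq R_0$ for small $\kappa$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{reduce} allows us to pass to the truncated potential and to replace $\psi_o$ by $\One_{J_0}(H_0)\psi_o$, with an error $\Oq(\lambda)$. Proposition \ref{kinetic} and a union bound in $T$ then give, for every admissible $a$,
\begin{equation}\label{final}
\sup_{0\leq T\leq q}\big|\vint{u^\lambda(T),a}-\vint{u^\lambda(0),a_T}\big|\leq q^K\lambda^\gamma\quad\text{w.o.p.}
\end{equation}
Since $K$ and $\gamma$ do not depend on $\kappa$, we can now fix $\kappa$ so small that $q^K\lambda^\gamma\leq\lambda^\kappa$. This proves item (1). Item (2) follows, because $\{a_T:T\leq T_0\}$ is compact in $\mathcal D$ for each $T_0$.

For item (3), the symbol $a=\phi(X/\sqrt T)g(|p|)$ with $T=q$ is admissible, so \eqref{final} applies. By \eqref{weyl} and \eqref{symb},
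\[
\vint{u^\lambda(0),a_T}=\int a_T(0,p)\,|\hat\psi_o(p)|^2\,dp+\Oq(\lambda^2)\,.
\]
The hypothesis on $\sigma$ ensures that $\nu_1,\nu_2>0$. For $0\leq T'\leq T$, let $h=e^{D(v)T'\Delta}[\phi(\cdot/\sqrt T)]$ and
\[
\tilde a=g(v)\Big(h+\frac1{\nu_1}\,p\cdot\nabla_Xh+\frac1{\nu_1\nu_2}\Big((p\cdot\nabla_X)^2-\frac{v^2}d\Delta_X\Big)h\Big)\,.
\]
The three terms are spherical harmonics in $\theta$ of degrees $0$, $1$ and $2$. A direct computation gives
\[
(\partial_{T'}-p\cdot\nabla_X-\I)\,\tilde a=O(T^{-3/2})\,.
\]
By the maximum principle, $a_T(0,p)=g(v)\,(e^{D(v)\Delta}\phi)(0)+O(T^{-1/2})$. This proves item (3).
\end{proof}

\appendix
\section{Appendix}

\subsection{Products at the critical H\"older exponent}
The following is the borderline case of Young's integration.

\begin{Lemma}\label{young}
Inequality \eqref{Y} holds on every bounded interval $I_0$.
\end{Lemma}
\begin{proof}
Normalize $N(A)=\|\Omega_1\|_*=\|\Omega_2\|_*=1$, and let $I\subset I_0$. The required bound is trivial if $|I|\leq1$. Otherwise divide $I$ into $2^k$ equal intervals $I'$ with left endpoints $t_{I'}$, and set
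\[
\Sigma_k=\sum_{I'}\Omega_1(t_{I'})\Big(\int_{I'}A\Big)\Omega_2(t_{I'})\,.
\]
Then $\|\Sigma_0\|\leq|I|^{1/2}$, and
\[
\|\Sigma_k-\Sigma_{k-1}\|\leq2^k\cdot2\Big(\frac{2^{-k}|I|}{|I_0|}\Big)^{1/2}(2^{-k}|I|)^{1/2}\leq2|I|^{1/2}.
\]
Once $2^{-k}|I|\leq1$, the sum $\Sigma_k$ differs from $\int_I\Omega_1A\Omega_2$ by at most $2|I|\,|I_0|^{-1/2}\leq2|I|^{1/2}$.
\end{proof}

\subsection{A commutator estimate}
This is an elementary case of the operator Lipschitz estimates in \cite{NP}.

\begin{Lemma}\label{comm}
If $Y$ and the commutators $[x_j,Y]$ are bounded, then for every $r>0$,
\[
\|[F(x),Y]\|\leq Cr^{-1}\max_{|\beta|\leq2d+2}\big(r^{|\beta|}\|\partial^\beta F\|_\infty\big)\,\max_j\|[x_j,Y]\|\,.
\]
\end{Lemma}
\begin{proof}
By scaling, take $r=1$. With $z=x-x'$, write $F(x)-F(x')=\sum_jz_j\,(M_j+M_j')(x,x')$, where
\[
M_j=\big(F(x)-F(x')\big)\frac{z_j\,(1-\chi(z))}{|z|^2}\,,\qquad M_j'=\chi(z)\int_0^1\partial_jF(x'+tz)\,dt\,.
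\]
It suffices to show that multiplying Schwartz kernels by $M_j$ or $M_j'$ acts boundedly on bounded operators. Multiplication by $e^{i(k\cdot x+k'\cdot x')}$ is an isometry, so any function with integrable Fourier transform acts boundedly. This settles $M_j$, since $z_j(1-\chi(z))/|z|^2$ is a symbol of order $-1$.

For $M_j'$, use a smooth partition of unity in $x$ at unit scale. The pieces have Fourier transforms that are uniformly bounded in $L^1$. Their supports have bounded overlap in both $x$ and $x'$, so the resulting operators are almost orthogonal.
\end{proof}

\subsection{Quoted inequalities}\label{quoted}
Let $n\geq2$. For self-adjoint Hilbert--Schmidt martingale differences $Z_j$, the inequality of Pisier and Xu \cite{PX} reads
\[
\E\tr\Big|\sum_jZ_j\Big|^n\leq C_n\,\E\tr\mathcal Q^{n/2},\qquad\mathcal Q=\sum_jZ_j^2\,.
\]
For deterministic self-adjoint $Z_\alpha$ and a white noise $\Xi$, the noncommutative Khintchine inequality \cite{LP} gives the same bound for $\int Z_\alpha\,\Xi(d\alpha)$, with $\mathcal Q=\int Z_\alpha^2\,d\alpha$. Now $\tr\mathcal Q^{n/2}\leq\|\mathcal Q\|^{n/2-1}\tr\mathcal Q$. Suppose that $\tr\mathcal Q$ is polynomially bounded and $\|\mathcal Q\|\preceq y^2$, with $y\geq\lambda^C$. Taking $n$ large then shows that the sum, or the integral, is $\preceq y$ in operator norm.

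For a differentiable function $Y$ of the noises, the Gaussian Poincar\'e inequality \cite{Pi} reads
\begin{equation}\label{poinc}
\E|Y-\E_RY|^n\leq C_n\,\E\Big(\int_R|D_\alpha Y|^2\,d\alpha\Big)^{n/2}.
\end{equation}

Finally, let $E$ lie in a compact subset of $(0,\infty)$, and let $\delta\leq E/2$. Since $6\geq2(d+1)/(d-1)$ for $d\geq2$, the Tomas--Stein theorem \cite[Chapter IX]{St}, integrated over the radius, gives
\begin{equation}\label{TS}
\|\One_{|H_0-E|\leq\delta}\,f\|_{L^6}\leq C\delta^{1/2}\|f\|\,.
\end{equation}

\end{document}
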